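\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\mathrm{sm}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
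\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Pluricanonical maps and large fundamental groups]{A polynomial bound for pluricanonical maps of varieties with generically large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth complex projective variety $Y$ of general type and dimension $n$ whose fundamental group is generically large, we prove that $|mK_Y|$ defines a birational map for every $m\geq(2n)^{35}$. This replaces Koll\'ar's exponential bound $10^n$ by a polynomial one. Without a hypothesis on the fundamental group, the optimal bound is known to grow at least doubly exponentially.

The analytic part of the proof bounds the volume of a line bundle from below by $n!$ times the von Neumann dimension of its space of $L^2$-sections on the universal cover. The algebraic part uses the factor $n!$ to halve the dimension of a log canonical centre at a cost independent of $n$. We do not decide whether the birationality bound itself can be made independent of $n$.
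\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec intro}
This paper applies $L^2$-index theory on the universal cover to the pluricanonical maps of complex projective varieties. We show that if the fundamental group is generically large, then the multiple of the canonical class needed to obtain a birational map grows at most polynomially with the dimension.

By theorems of Hacon--McKernan, Takayama and Tsuji \cite{HM,Takayama2,Tsuji}, there is a least integer $r_n$ such that $|mK_Y|$ is birational for all $m\geq r_n$ and all smooth projective $n$-folds $Y$ of general type. Esser--Totaro--Wang \cite{ETW} showed that $r_n$ grows at least doubly exponentially. The difficulty is that the canonical divisor of the canonical model is only $\Q$-Cartier, so that its intersection numbers can be very small. Varieties of maximal Albanese dimension behave quite differently. For these, Chen--Hacon \cite{CH} found a bound independent of $n$, and Jiang--Lahoz--Tirabassi \cite{JLT} proved that $|3K_Y|$ is birational. Their arguments depend on generic vanishing and on twisting by the elements of $\mathrm{Pic}^0(Y)$.

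Koll\'ar \cite{Kollar1,Kollar2} introduced a non-abelian counterpart of maximal Albanese dimension. A smooth projective variety $Y$ has \emph{generically large fundamental group} if, for every positive-dimensional subvariety $Z$ through a very general point of $Y$, with normalisation $Z^\nu$, the image of
$$\pi_1(Z^\nu)\to\pi_1(Y)$$
is infinite. Assuming this for the algebraic fundamental group, he proved that if $Y$ is of general type, then $|mK_Y|$ is non-empty for $m\geq 2$ and birational for $m\geq 10^n$; see \cite[Chapter 16]{Kollar2}. Takayama \cite{Takayama1} later established non-vanishing under the hypothesis on the topological fundamental group. To our knowledge, the exponential birationality bound has not been improved. The gap between it and the abelian case raises the following question.

\begin{question}
\label{question}
Let $m_n$ be the least integer such that $|mK_Y|$ is birational for all $m\geq m_n$ and all smooth projective $n$-folds $Y$ of general type with generically large fundamental group. Does $m_n$ grow subexponentially? Is it bounded?
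\end{question}

Our main result answers the first part.

\begin{theorem}
\label{thm main}
Let $Y$ be a smooth complex projective variety of general type and dimension $n\geq 1$, with generically large fundamental group. Then $|mK_Y|$ defines a birational map for every integer
$$m\geq(2n)^{35}.$$
\end{theorem}

\begin{remark}
The group $\pi_1(Y)$ is not assumed to be linear or residually finite, and nothing is assumed about the index of the canonical model. The exponent has not been optimised, and $(2n)^{35}<10^n$ only for $n\geq 77$. In subsection \ref{subsec small} we record a second bound that is smaller than $10^n$ for every $n$. The second part of Question \ref{question} is left open; in particular, we do not prove that $|3K_Y|$ is birational.
\end{remark}

The proof also controls the canonical degree of moving curves.

\begin{theorem}
\label{thm curves}
Let $Y$ be as in Theorem \ref{thm main}, and let $X$ be its canonical model. Then $K_X\cdot C>(2n)^{-34}$ for every irreducible curve $C$ through a very general point of $X$.
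\end{theorem}

The fundamental group enters through the next inequality. For a line bundle $N$ on $Y$, let $\cH(N)$ be the space of holomorphic $L^2$-sections of its pull-back to the universal cover, and let $\dim_\Gamma$ denote von Neumann dimension with respect to $\Gamma=\pi_1(Y)$.

\begin{theorem}
\label{thm volume}
Let $Y$ be a smooth complex projective variety of dimension $n\geq1$ with generically large fundamental group.
\begin{enumerate}[(i)]
\item For every line bundle $N$ on $Y$, we have $\vol(N)\geq n!\,\dim_\Gamma\cH(N)$.
\item For every big line bundle $L$ on $Y$, we have $\vol(K_Y+L)\geq n!$. In particular, if $Y$ is of general type, then $\vol(K_Y)\geq n!/2^n$.
\end{enumerate}
\end{theorem}

In maximal Albanese dimension, inequalities of this kind are due to Barja \cite{Barja} and Zhang \cite{Zhang}, who used Pardini's covering trick \cite{Pardini}. Here there need not be any finite covers. We replace them by sparse invariant random subsets of an orbit, along which we count leading terms as in the theory of Okounkov bodies \cite{LM}. To produce sections we twist on the universal cover by a weight of arbitrarily small curvature, an idea that goes back to Gromov \cite{Gromov}, Koll\'ar \cite{Kollar2} and Takayama \cite{Takayama1}.

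The deduction of Theorem \ref{thm main} uses the method of cutting down log canonical centres \cite{AS,Helmke,HM,Takayama2}. Lowering the dimension by one at a time loses a constant factor at each of $n$ steps. We show instead, using the factorial in Theorem \ref{thm volume} and Helmke's estimates \cite{Helmke}, that a constant factor suffices to halve the dimension. The base point has to be moved after each halving, so this argument concerns only one point at a time. A restriction lemma for covering families then allows us to separate two points.

Section \ref{sec prelim} collects the definitions and the known results that we use. Theorem \ref{thm volume} is proved in section \ref{sec volume}. In section \ref{sec centres} we construct isolated log canonical centres, and in section \ref{sec birational} we prove Theorems \ref{thm curves} and \ref{thm main}.

\section{Preliminaries}
\label{sec prelim}

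\subsection{Notation}
Varieties are irreducible and defined over $\C$. We write $X_\sm$ for the smooth locus of $X$, $X^\nu$ for its normalisation, $\fm_x$ for the ideal of a point and $I_W$ for the ideal of a subvariety. A subset of $X$ is \emph{small} if it lies in a countable union of proper closed subsets. For a $\Q$-divisor $D$, the set of effective $\Q$-divisors that are $\Q$-linearly equivalent to $D$ is denoted by $|D|_\Q$. We follow \cite{KM} for singularities of pairs and \cite{Lazarsfeld} for volumes and multiplier ideals. The set $\N$ contains $0$.

\subsection{Subvarieties through very general points}
Having generically large fundamental group is a birational invariant of smooth projective varieties \cite[Chapter 4]{Kollar2}.

\begin{definition}
A projective variety of positive dimension is \emph{admissible} if its resolutions are of general type and have generically large fundamental group.
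\end{definition}

\begin{lemma}
\label{lem families}
Let $X$ be admissible. There is a small subset $\Sigma\subseteq X$ such that every positive-dimensional subvariety $Z\not\subseteq\Sigma$ has the following properties:
\begin{enumerate}[(i)]
\item there are a smooth affine variety $B$, a smooth projective morphism $\cZ\to B$ with connected fibres, a fibre $F$, and a morphism $g\colon\cZ\to X$ that maps $F$ birationally onto $Z$ and is smooth at the generic point of $F$;
\item $Z$ is admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $X$ is smooth. By Noetherian induction on the Hilbert scheme, there are countably many smooth projective families $\cZ\to B$ over smooth affine bases, with morphisms $g\colon\cZ\to X$, whose fibres include a resolution of each subvariety of $X$. If $g$ is not dominant, we put the closure of its image into $\Sigma$. Otherwise $g$ is smooth over a dense open subset of $X$, and we put the complement into $\Sigma$. This gives (i).

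In the situation of (i), we can cut down $B$ so that $g$ becomes \'etale at the generic point of $F$. Then $K_F-g^*K_X|_F$ is effective. Write $K_X$ as the sum of an ample and an effective $\Q$-divisor, and add the support of the latter to $\Sigma$. Then $g^*K_X|_F$ is big, so $F$ is of general type. Finally, add to $\Sigma$ the small set excluded in the definition of a generically large fundamental group. A positive-dimensional subvariety $V$ through a very general point of $F$ maps birationally onto a subvariety not contained in $\Sigma$. Hence $\pi_1(V^\nu)$ has infinite image in $\pi_1(X)$, and so also in $\pi_1(F)$.
\end{proof}

\subsection{$L^2$-sections and von Neumann dimension}
\label{subsec L2}
Let $Y$ be a smooth projective variety, $\widetilde Y$ its universal cover and $\Gamma=\pi_1(Y)$. The space $\cH(M)$ of a line bundle $M$ is defined using smooth metrics pulled back from $Y$. By the mean value inequality, its elements are bounded and tend to zero at infinity. If $h$ is a singular Hermitian metric on a line bundle over $Y$, with multiplier ideal $\cI(h)$, we let $\cH(M,h)\subseteq\cH(M)$ be the closed subspace of sections whose germs lie in the pull-back of $\cI(h)$.

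Nadel's vanishing theorem on $\widetilde Y$ and the extension of Atiyah's $L^2$-index theorem \cite{Atiyah} to coherent sheaves together give the following.

\begin{theorem}[Campana--Demailly \cite{CD}, Eyssidieux \cite{Eyssidieux}]
\label{thm index}
Let $L$ be a line bundle on $Y$ with a singular Hermitian metric $h$ whose curvature current dominates a K\"ahler form. Then
$$\dim_\Gamma\cH(K_Y+L,h)=h^0\big(Y,\cO_Y(K_Y+L)\otimes\cI(h)\big).$$
\end{theorem}

We will also need the dimension of a random subspace. Give $\Omega=[0,1]^\Gamma$ the product of the Lebesgue measures and the action $(\gamma\omega)_\delta=\omega_{\gamma^{-1}\delta}$. For a separable Hilbert space $\mathcal K$, a \emph{random subspace} of $\ell^2(\Gamma)\otimes\mathcal K$ is a measurable field $V$ of closed subspaces with $V(\gamma\omega)=\gamma V(\omega)$. Put
$$\dim V\coloneqq\int_\Omega\Tr\big(p\,P_{V(\omega)}\,p\big)\,d\omega,$$
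where $P_{V(\omega)}$ and $p$ are the orthogonal projections onto $V(\omega)$ and $\delta_1\otimes\mathcal K$. This is the von Neumann dimension over $L^\infty(\Omega)\rtimes\Gamma$; see \cite{Connes}. It is monotone, it equals $\dim_\Gamma$ on constant fields, and it is continuous along decreasing sequences of finite dimension. If $T$ is a bounded equivariant measurable field of operators, then
\begin{equation}
\label{eq rank nullity}
\dim V=\dim(V\cap\ker T)+\dim\overline{TV}.
\end{equation}

\subsection{Log canonical centres}
\label{subsec lc}
In this subsection $X$ is a normal projective variety of dimension $n$ such that $K=K_X$ is $\Q$-Cartier and ample. Let $x\in X_\sm$ and $\Delta\in|\lambda K|_\Q$, and suppose that $(X,\Delta)$ is log canonical (lc) at $x$.

Near $x$, every component of an intersection of lc centres is an lc centre \cite{Kawamata1}. Thus if the pair is not klt at $x$, there is a \emph{minimal centre} at $x$, contained in all lc centres through $x$. If the pair is klt at $x$, we declare the minimal centre to be $X$.

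\begin{definition}
The divisor $\Delta$ is \emph{exceptional at $x$ with centre $W$} if $W$ is its minimal centre at $x$ and at most one lc place has a centre containing $x$. The \emph{local discrepancy} of $\Delta$ at $x$ is
$$b_x(\Delta)\coloneqq\max\{t\geq0\colon(X,\Delta,\fm_x^t)\text{ is lc at }x\}\in[0,n].$$
\end{definition}

\begin{lemma}[Tie-breaking]
\label{lem tie}
Let $W$ be the minimal centre of $\Delta$ at $x$. There are divisors $\Delta_j\in|\lambda_jK|_\Q$, exceptional at $x$ with centre $W$, such that $\lambda_j\to\lambda$ and $\Delta_j\geq(1-\frac1j)\Delta$. They satisfy $\limsup_j b_x(\Delta_j)\leq b_x(\Delta)$.
\end{lemma}
\begin{proof}
The first assertion is the usual perturbation argument \cite[Proposition 8.7.1]{Kollar3}. For the second, take a divisor $E$ over $X$ that computes $b_x(\Delta)$. Its log discrepancy for $\Delta_j$ exceeds its log discrepancy for $\Delta$ by at most $\frac1j\ord_E\Delta$.
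\end{proof}

\begin{theorem}[Helmke {\cite[Theorem 4.3]{Helmke}}]
\label{thm Helmke}
If $W$ is the minimal centre of $\Delta$ at $x$, then
$$\mult_xW\leq\binom{n-\lceil b_x(\Delta)\rceil}{n-\dim W}.$$
\end{theorem}

Suppose that $\Delta$ is exceptional at $x$ with centre $W\neq X$. Choose a log resolution $\pi\colon X'\to X$ on which the lc place $E$ is a divisor, and write
$$K_{X'}+E+\Delta'=\pi^*(K+\Delta),\qquad\Delta_E=\Delta'|_E,\qquad f=\pi|_E\colon E\to W.$$
Let $\fa$ be a formal product of ideals with non-negative rational exponents, none of which vanishes identically on $W$. This includes the case of an effective $\Q$-Cartier divisor not containing $W$. We call $(\Delta,\fa)$ exceptional at $x$ if $(X,\Delta,\fa)$ is lc at $x$ and $E$ is its only lc place whose centre contains $x$.

\begin{lemma}
\label{lem inversion}
The pair $(\Delta,\fa)$ is exceptional at $x$ if and only if $(E,\Delta_E,\fa\cO_E)$ is sub-klt near $f^{-1}(x)$.
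\end{lemma}
\begin{proof}
Both conditions are unchanged if we pass to a higher resolution, so we may assume that $\fa$ pulls back to a $\Q$-divisor $G$ and that $E+\Delta'+G$ has simple normal crossings. Let $R$ be the union of the components of $\Delta'+G$ with coefficient at least $1$. The first condition says that $R$ misses $\pi^{-1}(x)$, and the second that it misses $E\cap\pi^{-1}(x)$. The divisor $-(K_{X'}+E+\Delta'+G)$ is $\pi$-nef, so $(E\cup R)\cap\pi^{-1}(x)$ is connected by \cite[Theorem 5.48]{KM}. The two conditions are therefore equivalent.
\end{proof}

We use Kawamata's subadjunction \cite{Kawamata2} in the following form, in which the pair is only required to be lc at the generic point of the centre.

\begin{theorem}[Fujino--Hashizume {\cite[Theorem 1.1]{FH}}]
\label{thm subadjunction}
Let $V$ be a normal variety and $\Theta$ an effective $\Q$-divisor such that $K_V+\Theta$ is $\Q$-Cartier. Let $W$ be a projective lc centre of $(V,\Theta)$, and $A$ a big $\Q$-Cartier divisor on $W^\nu$. Then there is an effective $\Q$-divisor $\Theta_W$ on $W^\nu$ with
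$$K_{W^\nu}+\Theta_W\sim_\Q(K_V+\Theta)|_{W^\nu}+A.$$
If $W$ is normal, then $\Theta_W$ can be chosen so that $(W,\Theta_W)$ is not lc at any point of $W$ where $(V,\Theta)$ is not lc.
\end{theorem}

The cited theorem gives a generalised pair on $W^\nu$, with effective boundary and with moduli part nef on some birational model, and it identifies the non-lc locus of that pair. The version above follows by replacing the sum of the moduli part and the pull-back of $A$, which is big, by an effective divisor, and pushing forward.

Finally, divisors can be extended from the normalisation of a subvariety.

\begin{lemma}
\label{lem extension}
Each subvariety $Z\subseteq X$ has a dense open subset $Z^\circ\subseteq Z_\sm$ with the following property. Given $D_Z\in|\lambda K|_{Z^\nu}|_\Q$ and $\eps>0$, there is a divisor $D\in|\lambda'K|_\Q$ with $\lambda'<\lambda+\eps$ that does not contain $Z$ and whose restriction to $Z^\circ$ equals that of $D_Z$.
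\end{lemma}
\begin{proof}
Let $H$ be a Cartier multiple of $K$. Fix a non-zero section $a$ of a power of $\cO_Z(H)$ lying in the conductor of $Z^\nu\to Z$, and put $Z^\circ=Z_\sm\cap\{a\neq0\}$. Write $D_Z=\frac1k\dv(s)$, with $s$ a section of a power of $\cO_{Z^\nu}(H)$. Then $as^j$ is a section on $Z$, and for large $j$ it extends to $X$ by Serre vanishing. Take $D$ to be $\frac1{jk}$ times the divisor of an extension.
\end{proof}

\section{A volume inequality}
\label{sec volume}
In this section we prove Theorem \ref{thm volume}. Let $Y$ be as in its statement, and note that $\Gamma$ is infinite.

Fix an ample line bundle $A$, with a smooth metric $h_A$ of positive curvature $\Theta_A$, such that $G\coloneqq K_Y+A$ has a non-zero section and the elements of $\cH(A)$ have no common zero. Every sufficiently ample $A$ has the latter property, by H\"ormander's estimates applied to cut-off logarithmic weights, whose curvature is uniformly bounded below because $Y$ is compact.

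\begin{lemma}
\label{lem upper}
For every line bundle $M$ on $Y$, we have $\dim_\Gamma\cH(M)\leq h^0(Y,M+G)$.
\end{lemma}
\begin{proof}
We may assume that $\cH(M)\neq0$. If $\{f_i\}$ is an orthonormal basis, then $(\sum|f_i|^2)^{-1}$ is a $\Gamma$-invariant singular metric with semipositive curvature, and so descends to a metric $h_M$ on $M$. Every element of $\cH(M)$ is bounded for this metric. Hence multiplication by a non-zero section of $G$ is a bounded equivariant injection of $\cH(M)$ into $\cH(K_Y+A+M,h_Ah_M)$. Now apply Theorem \ref{thm index}.
\end{proof}

\subsection{Jets along an orbit}
Let $x\in\widetilde Y$ lie over a very general point $y\in Y$. Then no compact irreducible analytic subset of positive dimension passes through $x$. Indeed, the image of such a subset would be a subvariety $Z\ni y$ such that $\pi_1(Z^\nu)$ has finite image in $\Gamma$.

Fix coordinates $z$ centred at $y$ and local frames of the line bundles in use, and pull them back to all points of $\Gamma x$. The next lemma is a variant of the construction of sections in \cite{Takayama1}.

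\begin{lemma}
\label{lem jets}
Let $(L,h)$ be as in Theorem \ref{thm index}, with $h$ smooth near $y$. Then for every $k\geq0$, each $k$-jet at $x$ is the jet of an element of $\cH(K_Y+L,h)$.
\end{lemma}
\begin{proof}
Choose $\eps>0$ such that the curvature of $h$ is at least $2\eps\Theta_A$, and an integer $l$ with $\eps l\geq n+k$. Let $\cH_l\subseteq\cH(A)$ consist of the sections vanishing to order at least $l$ at $x$. It has finite codimension.

We claim that $x$ is isolated in the common zero set of $\cH_l$. If not, this set has a positive-dimensional irreducible component $Z$ through $x$, which is closed and non-compact. The sum of the squared norms of an orthonormal basis of $\cH(A)$ is a positive, continuous, $\Gamma$-invariant function, so it is bounded away from zero. On $Z$, however, it equals the corresponding finite sum for $\cH_l^\perp$, which tends to zero at infinity. This contradiction proves the claim.

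Put $\psi=\log\sum|s_i|_{h_A}^2$, where $\{s_i\}$ is an orthonormal basis of $\cH_l$. Then $\psi$ is bounded above, it is smooth on a punctured neighbourhood of $x$, and $e^\psi=O(|z|^{2l})$ near $x$. The metric $he^{-\eps\psi}$ has curvature at least $\eps\Theta_A$.

Let $P$ be a polynomial representing the given jet, and let $\chi$ be a cut-off function with small support that equals $1$ near $x$. By the $L^2$-estimates on the complete K\"ahler manifold $\widetilde Y$ \cite[Th\'eor\`eme 5.1]{Demailly}, the equation $\bar\partial u=\bar\partial(\chi P)$ has a solution that is square-integrable for $he^{-\eps\psi}$. Since $\eps l\geq n+k$, the $k$-jet of $u$ at $x$ vanishes. Since $\psi$ is bounded above, the holomorphic section $\chi P-u$ is square-integrable for $h$, and hence lies in $\cH(K_Y+L,h)$.
\end{proof}

Let $\Phi\subseteq\Gamma$ be a finite symmetric set containing $1$. A set $S\subseteq\Gamma$ is \emph{$\Phi$-separated} if $s^{-1}s'\notin\Phi$ for all distinct $s,s'\in S$.

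\begin{lemma}
\label{lem interpolation}
For each $k\geq0$ there is a set $\Phi$ as above with the following property. Let $S$ be $\Phi$-separated, let $s\in S$, and let $u\in\N^n$ with $|u|\leq k$. Then $2G$ has a bounded holomorphic section $\tau_{s,u}$ on $\widetilde Y$ whose $k$-jet is $z^u$ at $sx$ and zero at $s'x$ for all $s'\in S\setminus\{s\}$.
\end{lemma}
\begin{proof}
Let $J$ be the algebra of $k$-jets, normed by the sum of the absolute values of the coefficients, and let $j_\gamma$ denote the $k$-jet at $\gamma x$. By Lemma \ref{lem jets}, there are $g_u\in\cH(G)$ with $j_1g_u=z^u$. Cauchy's estimates give $\sum_\gamma\|j_\gamma g_u\|^2<\infty$. Thus $t_u\coloneqq g_ug_0$ is a bounded section of $2G$ with
$$j_1t_u=z^u,\qquad\sum_{\gamma\in\Gamma}\|j_\gamma t_u\|<\infty.$$
Choose $\Phi$ so that $\sum_{\gamma\notin\Phi}\|j_\gamma t_u\|\leq\frac12$ for all $|u|\leq k$.

For $c=(c_{s,u})\in\ell^1(S;J)$, the sum of translates $t_c=\sum c_{s,u}\,s\cdot t_u$ is a bounded holomorphic section. As $j_{s'}(s\cdot t_u)=j_{s^{-1}s'}t_u$, the operator $c\mapsto(j_{s'}t_c)_{s'\in S}$ on $\ell^1(S;J)$ is within distance $\frac12$ of the identity. It is therefore surjective.
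\end{proof}

\subsection{Leading terms along a random set}

\begin{proposition}
\label{prop growth}
For every line bundle $N$ on $Y$ and every integer $q\geq1$,
$$\dim_\Gamma\cH(qN+2G)\geq q^n\dim_\Gamma\cH(N).$$
\end{proposition}
\begin{proof}
Take $\Phi$ from Lemma \ref{lem interpolation} with $k=n(q-1)$. For $\omega\in\Omega$, put
$$S(\omega)=\{\gamma\in\Gamma\colon\omega_\gamma>\omega_{\gamma\phi}\text{ for all }\phi\in\Phi\setminus\{1\}\}.$$
This set is $\Phi$-separated and depends equivariantly on $\omega$. It contains $1$ with probability $1/|\Phi|$, so it is almost surely non-empty, by ergodicity of the action on $\Omega$.

Order $\N^n$ first by total degree and then lexicographically. This order is compatible with addition, and each element has finitely many predecessors. For a holomorphic section $f$, let $\nu_s(f)$ be the least exponent in its Taylor series at $sx$, with $\nu_s(0)=\infty$. For a line bundle $M$ and $\alpha\in\N^n$, consider the random subspace
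$$\cH_{\geq\alpha}(M)=\{f\in\cH(M)\colon\nu_s(f)\geq\alpha\text{ for all }s\in S\}.$$
Taking the coefficient of $z^\alpha$ at each point of $Sx$ is a bounded equivariant field of operators into $\ell^2(S)\subseteq\ell^2(\Gamma)$. Let $V_\alpha(M)$ be the closure of the image of $\cH_{\geq\alpha}(M)$. The kernel on $\cH_{\geq\alpha}(M)$ is the next term of the filtration, and the intersection of all terms is almost surely zero. Since $\cH(M)$ has finite dimension by Lemma \ref{lem upper}, \eqref{eq rank nullity} gives
\begin{equation}
\label{eq graded}
\dim_\Gamma\cH(M)=\sum_{\alpha\in\N^n}\dim V_\alpha(M).
\end{equation}

We claim that for every $u\in\{0,\ldots,q-1\}^n$,
\begin{equation}
\label{eq inclusion}
V_\alpha(N)\subseteq V_{q\alpha+u}(qN+2G).
\end{equation}
Fix $\omega$, and let $S_\alpha$ be the set of $s\in S$ for which some $f\in\cH_{\geq\alpha}(N)$ has $\nu_s(f)=\alpha$. Then $V_\alpha(N)\subseteq\ell^2(S_\alpha)$. For such $s$ and $f$, the section $f^q\tau_{s,u}$ lies in $\cH(qN+2G)$, because $f$ is square-integrable and both $f$ and $\tau_{s,u}$ are bounded. Its least exponent at $sx$ is $q\alpha+u$. At every other point of $Sx$, it vanishes to order at least $q|\alpha|+k+1>|q\alpha+u|$. Hence $\delta_s\in V_{q\alpha+u}(qN+2G)$ for all $s\in S_\alpha$, which proves \eqref{eq inclusion}.

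The exponents $q\alpha+u$ are distinct for distinct pairs $(\alpha,u)$, so the proposition follows from \eqref{eq graded} and \eqref{eq inclusion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm volume}]
By Proposition \ref{prop growth} and Lemma \ref{lem upper},
$$q^n\dim_\Gamma\cH(N)\leq h^0(Y,qN+3G).$$
Given a rational $\eps>0$, the right-hand side is at most $h^0(Y,q(N+\eps A))$ for all sufficiently large and divisible $q$. Thus $n!\dim_\Gamma\cH(N)\leq\vol(N+\eps A)$, and (i) follows from the continuity of the volume.

For (ii), write $L$ as the sum of an ample and an effective $\Q$-divisor. This gives a metric $h$ as in Theorem \ref{thm index} that is smooth on a Zariski open set. By Lemma \ref{lem jets}, the space $\cH(K_Y+L,h)$ is non-zero, so its von Neumann dimension is positive. By Theorem \ref{thm index}, this dimension is an integer. Hence $\dim_\Gamma\cH(K_Y+L)\geq1$, and (i) applies. The last assertion is the case $L=K_Y$.
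\end{proof}

\section{Isolated log canonical centres}
\label{sec centres}
From now on, $X$ is the canonical model of an admissible variety of dimension $n$. It exists by \cite{BCHM}, it has canonical singularities, and $K=K_X$ is ample. Let $\Sigma$ be a small set as in Lemma \ref{lem families} that contains the singular locus. We are free to enlarge it.

\subsection{Halving the dimension}
We first apply Theorem \ref{thm volume} to the centres themselves.

\begin{lemma}
\label{lem degree}
Let $\Delta\in|\lambda K|_\Q$ be lc at $x\notin\Sigma$, with minimal centre $W$ of dimension $w>0$. Then
$$(K^w\cdot W)^{1/w}>\frac{w}{2e(1+\lambda)}.$$
\end{lemma}
\begin{proof}
Let $W'\to W^\nu$ be a resolution. Since $W$ is admissible, Theorem \ref{thm volume} gives $\vol(K_{W'})\geq w!/2^w>(w/2e)^w$. If $W=X$, this suffices. Otherwise, for each rational $\eps>0$, Theorem \ref{thm subadjunction} gives an effective $\Theta_W$ with
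\begin{equation}
\label{eq subadjunction}
K_{W^\nu}+\Theta_W\sim_\Q(1+\lambda+\eps)K|_{W^\nu}.
\end{equation}
Pluricanonical forms on $W'$ push forward to $W^\nu$, so $\vol(K_{W'})\leq(1+\lambda+\eps)^wK^w\cdot W$. Let $\eps\to0$.
\end{proof}

The next lemma is the inductive step of Helmke's method \cite{Helmke}, in the form that we need.

\begin{lemma}
\label{lem drop}
Let $\Delta$ be exceptional at $x\in X_\sm$ with centre $W$ of positive dimension. Let $kK$ be Cartier, and let $s\in H^0(X,kK)$ be a section with $s|_W\neq0$ whose germ at $x$ lies in $\fm_x^r+I_W$, where $r\geq1$. Put $D=\frac1k\dv(s)$, and let $c$ be the largest number such that $\Delta+cD$ is lc at $x$. Then the minimal centre of $\Delta+cD$ at $x$ is a proper subvariety of $W$, and
$$b_x(\Delta+cD)\leq b_x(\Delta)-\frac{cr}{k}.$$
\end{lemma}
\begin{proof}
At the threshold there is an lc centre through $x$ that is contained in $D$. So the new minimal centre lies in $W\cap D\neq W$.

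Put $b'=b_x(\Delta+cD)$. If $W=X$, then $s\in\fm_x^r$ and the inequality is immediate. Otherwise, let $\theta\in(0,1)$ be rational. The pair $(\Delta,(s)^{\theta c/k}\fm_x^{\theta b'})$ is a convex combination of a pair that is exceptional at $x$ and one that is lc at $x$. It is therefore exceptional at $x$, and by Lemma \ref{lem inversion} its restriction to $E$ is sub-klt near $f^{-1}(x)$. Since $s\cO_E\subseteq\fm_x^r\cO_E$, the pair
$$\big(E,\Delta_E,\fm_x^{\theta(cr/k+b')}\cO_E\big)$$
is also sub-klt there. By Lemma \ref{lem inversion} again, $\theta(cr/k+b')\leq b_x(\Delta)$. Let $\theta\to1$.
\end{proof}

\begin{proposition}
\label{prop halving}
For every $x\notin\Sigma$, there is a divisor $\Delta\in|\lambda K|_\Q$ with $1+\lambda<2^{34}$ that is exceptional at $x$ with centre of dimension at most $n/2$.
\end{proposition}
\begin{proof}
For $\Delta\in|\lambda K|_\Q$ that is lc at $x$, define
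$$\Psi(\Delta)\coloneqq\log(1+\lambda)+4e\int_0^{b_x(\Delta)/n}4^{1-t}\,dt.$$
The zero divisor is exceptional at $x$ with centre $X$, and
$$\Psi(0)=\frac{12e}{\log4}<23.54<34\log2.$$
Suppose that $\Delta$ is exceptional at $x$ with centre $W$ of dimension $w>n/2$, and that $\Psi(\Delta)<34\log 2$. It suffices to construct another divisor, exceptional at $x$ with a smaller centre, that satisfies the same inequality.

Write $b=b_x(\Delta)$ and $\mu=\mult_xW$. Theorem \ref{thm Helmke} gives $\mu\leq2^{n-b}$, so $\mu^{1/w}\leq4^{1-b/n}$. By Lemma \ref{lem degree}, the number
$$p\coloneqq\frac{n}{4e(1+\lambda)4^{1-b/n}}$$
satisfies $\mu p^w<K^w\cdot W$. For large and divisible $k$, put $r=\lceil pk\rceil$. The dimension of $H^0(W,kK|_W)$ is asymptotic to $(K^w\cdot W)k^w/w!$, while the length of $\cO_{W,x}/\fm_x^r$ is asymptotic to $\mu p^wk^w/w!$. Hence there is a non-zero section on $W$ that lies in $\fm_x^r\cO_W$. It extends to $X$ by Serre vanishing.

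Apply Lemma \ref{lem drop} to this section, and put $b'=b_x(\Delta+cD)$. Then $cp\leq b-b'$, so
$$\log\frac{1+\lambda+c}{1+\lambda}\leq\frac{c}{1+\lambda}\leq4e\cdot4^{1-b/n}\,\frac{b-b'}{n}\leq4e\int_{b'/n}^{b/n}4^{1-t}\,dt.$$
Thus $\Psi(\Delta+cD)\leq\Psi(\Delta)<34\log2$, and the minimal centre has become smaller. By Lemma \ref{lem tie}, we can make this divisor exceptional at $x$ while keeping the centre and the strict inequality.
\end{proof}

\subsection{Iteration}
Below dimension $n/2$, the multiplicity of the centre at $x$ becomes too costly. We avoid this by moving to a general point of the centre and starting again on the centre itself. We say that $x$ is an \emph{isolated non-klt point} of a pair if the pair is not klt at $x$ but is klt on a punctured neighbourhood of $x$.

\begin{proposition}
\label{prop isolated}
There is a dense open subset $U\subseteq X_\sm$ such that every $x\in U$ is an isolated non-klt point of some $\Delta\in|\lambda K|_\Q$ with $1+\lambda<(2n)^{34}$.
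\end{proposition}
\begin{proof}
Call a point of $X_\sm$ \emph{good} if such a divisor exists. For fixed $k$ and $\lambda$, consider the pairs $(x,D)\in X_\sm\times|kK|$ such that $x$ is an isolated non-klt point of $\frac\lambda kD$. They form a constructible set, as one sees by stratifying $|kK|$ so that there are simultaneous log resolutions. The good points thus form a countable union of constructible sets, and it suffices to prove that this union is not small. Since $\Sigma$ can be enlarged at will, it suffices to find one good point outside $\Sigma$.

We argue by induction on $n$. Choose $x_0\notin\Sigma$, and let $\Delta_0\in|\lambda_0K|_\Q$ be given by Proposition \ref{prop halving}, with centre $W$ of dimension $w\leq n/2$. If $w=0$, which is always the case for $n=1$, then $x_0$ is good.

Suppose that $w>0$. Choose a small rational $\eps>0$, and let $\Theta_W$ be as in \eqref{eq subadjunction} for $\Delta_0$. Let $x$ be a very general point of $W$. Then $x\notin\Sigma$, $x$ lies in $W^\circ$ and outside $\Theta_W$, and $\Delta_0$ is exceptional at $x$ with centre $W$. Moreover, in the notation of subsection \ref{subsec lc}, the morphism $f$ and its restrictions to all strata of $\Delta_E$ are smooth over a neighbourhood of $x$.

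The variety $W$ is admissible, so the induction hypothesis applies to its canonical model. This model is isomorphic to $W^\nu$ near $x$, and its pluricanonical forms define pluricanonical forms on $W^\nu$. We obtain a divisor $\Delta_1\in|\lambda_1K_{W^\nu}|_\Q$, with $1+\lambda_1<(2w)^{34}$, that has $x$ as an isolated non-klt point. Then
$$\Delta_1+\lambda_1\Theta_W\sim_\Q\lambda_1(1+\lambda_0+\eps)K|_{W^\nu}.$$
By Lemma \ref{lem extension}, there is a divisor $D\in|\lambda_2K|_\Q$, with $\lambda_2<\lambda_1(1+\lambda_0+\eps)+\eps$, that does not contain $W$ and restricts to $\Delta_1$ near $x$.

Let $c\leq1$ be the log canonical threshold of $(W,\Delta_1)$ at $x$. For $t\geq0$ and $x'\in W$ near $x$, the smoothness of $f$ on the strata shows that $(E,\Delta_E+tf^*\Delta_1)$ is sub-klt near $f^{-1}(x')$ exactly when $(W,t\Delta_1)$ is klt at $x'$. By Lemma \ref{lem inversion}, $\Delta_0+tD$ is exceptional at $x$ for $t<c$, so $\Delta_0+cD$ is lc at $x$. By the same lemma, $\Delta_0+cD$ is not exceptional at $x$, but it is exceptional at all nearby points of $W\setminus\{x\}$. Hence it has an lc centre through $x$ whose intersection with $W$ has $x$ as an isolated point. Its minimal centre at $x$ is therefore $\{x\}$.

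By Lemma \ref{lem tie}, $x$ is an isolated non-klt point of a divisor in $|\lambda K|_\Q$, where
$$1+\lambda<(1+\lambda_0)(1+\lambda_1)+(\lambda_1+2)\eps.$$
Since $1+\lambda_0<2^{34}$ and $1+\lambda_1<n^{34}$, the right-hand side is less than $(2n)^{34}$ if $\eps$ was chosen small enough in terms of $\lambda_0$ and $n$. So $x$ is good.
\end{proof}

\section{Birationality}
\label{sec birational}
Let $\Lambda$ be a number such that each point of some dense open set $U\subseteq X_\sm$ is an isolated non-klt point of a divisor in $|\lambda K|_\Q$ with $1+\lambda<\Lambda$. By Proposition \ref{prop isolated}, we may take $\Lambda=(2n)^{34}$. Enlarge $\Sigma$ so that it contains $X\setminus U$.

\subsection{Restriction to moving subvarieties}
A divisor with an isolated non-klt point at $x$ may contain a given subvariety through $x$, in which case it cannot simply be restricted. The following lemma overcomes this without increasing $\Lambda$.

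\begin{lemma}
\label{lem restriction}
Let $Z\not\subseteq\Sigma$ be a subvariety of positive dimension. For a general point $x\in Z$, there is a divisor $D\in|\lambda K|_\Q$, with $1+\lambda<\Lambda$, such that $D$ does not contain $Z$ and $(Z,D|_Z)$ is not lc at $x$.
\end{lemma}
\begin{proof}
Take $\cZ\to B$, $F$ and $g$ from Lemma \ref{lem families}, and let $b\in B$ be the image of $F$. Since $x$ is general, it lies in $U\cap Z^\circ$, and $x=g(z)$ for a point $z\in F$ at which $g$ is smooth and $F\to Z$ is a local isomorphism.

Take a divisor having $x$ as an isolated non-klt point. It is klt at the generic point of $Z$. Multiplying it by a rational number slightly larger than $1$, we obtain $\Delta\in|\lambda'K|_\Q$, with $1+\lambda'<\Lambda$, that is not lc at $x$ and is still klt at the generic point of $Z$. If $Z=X$, we are done. Otherwise, $(\cZ,g^*\Delta)$ is not lc at $z$ and is klt at the generic point of $F\neq\cZ$.

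Let $c>0$ be the log canonical threshold of $I_F=\fm_b\cO_\cZ$ for this pair at the generic point of $F$. A divisor computing the threshold has centre $F$. Choose an integer $l>c$, and let $\Xi$ be $c/l$ times the sum of the pull-backs of the divisors of $l$ general linear combinations of generators of $\fm_b$. Then $(\cZ,g^*\Delta+\Xi)$ is lc at the generic point of $F$, has $F$ as an lc centre, and is not lc at $z$.

We have $\Xi\sim_\Q0$ and $K_\cZ|_F\sim K_F$, and $g^*K|_F$ is big. So for each rational $\eps>0$, Theorem \ref{thm subadjunction} gives an effective divisor
$$D_F\sim_\Q(\lambda'+\eps)g^*K|_F$$
such that $(F,D_F)$ is not lc at $z$. It is the pull-back of a divisor on $Z^\nu$. Taking $\eps$ small and applying Lemma \ref{lem extension} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm curves}]
Apply Lemma \ref{lem restriction} with $Z=C$ and $\Lambda=(2n)^{34}$. The divisor $D|_C$ has a coefficient greater than $1$, so $\lambda K\cdot C>1$.
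\end{proof}

We pass from general to special points by semicontinuity, as in \cite{AS}.

\begin{lemma}
\label{lem special}
Let $\Delta$ be lc at $x\notin\Sigma$, with minimal centre $W$ of positive dimension. Then there is a divisor $D\in|\lambda K|_\Q$, with $1+\lambda<\Lambda$, such that $D$ does not contain $W$ and $\Delta+D$ is not lc at $x$.
\end{lemma}
\begin{proof}
First note that for all $x'$ in a dense open subset of $W$ and all effective $\Q$-Cartier divisors $D$ not containing $W$,
\begin{equation}
\label{eq easy adjunction}
(W,D|_W)\text{ is not lc at }x'\quad\Longrightarrow\quad(X,\Delta+D)\text{ is not lc at }x'.
\end{equation}
This is clear if $W=X$. Otherwise, take an lc place $E$ with centre $W$ on a log resolution of $\Delta$, and define $\Delta_E$ and $f$ as in subsection \ref{subsec lc}. Over a general $x'$, there is a point of $E$ outside $\Delta_E$ at which $f$ is smooth. If $\Delta+D$ is lc at $x'$, then $(E,f^*D|_W)$ is lc at this point by adjunction, and so $(W,D|_W)$ is lc at $x'$.

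For each $k$ such that $kK$ is Cartier, choose a complement $V_k\subseteq H^0(X,kK)$ to the space of sections vanishing on $W$. For rational $\lambda\in(0,\Lambda-1)$, consider the set of pairs
$$(x',[s])\in(W\cap X_\sm)\times\mathbb P(V_k)$$
such that $\Delta+\frac\lambda k\dv(s)$ is not lc at $x'$. It is closed, by the semicontinuity of log canonical thresholds \cite[Theorem 3.1]{DK}. Its projection $W_{k,\lambda}$ is therefore closed in $W\cap X_\sm$. By Lemma \ref{lem restriction} and \eqref{eq easy adjunction}, the countably many sets $W_{k,\lambda}$ cover a dense open subset of $W$. Hence one of them equals $W\cap X_\sm$, and so contains $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

\begin{proof}
We show that the $m$-canonical map is birational for every $m\geq2n\Lambda$. The theorem is the case $\Lambda=(2n)^{34}$.

Let $x_1,x_2\notin\Sigma$ be distinct. For a divisor $\Delta$, let $T(\Delta)\subseteq\{x_1,x_2\}$ be the set of those points at which $\Delta$ is lc. Call $\Delta$ \emph{adapted, with centre $W$}, if $T(\Delta)$ is non-empty and $W$ is the minimal centre at each of its points. The zero divisor is adapted, with centre $X$.

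Suppose that $\Delta\in|\lambda K|_\Q$ is adapted, with centre $W$ of positive dimension. For each $t\in T(\Delta)$, take a divisor $D_t$ from Lemma \ref{lem special}, and let $D$ be their sum. Let $c<1$ be the largest number such that $\Delta'=\Delta+cD$ is lc at some point of $T(\Delta)$. At each $t\in T(\Delta')$ there is an lc centre contained in $D$, so the minimal centre $W_t$ of $\Delta'$ at $t$ is a proper subvariety of $W$.

The divisor $\Delta'$ is adapted unless $T(\Delta')=\{x_1,x_2\}$ and $W_{x_1}\neq W_{x_2}$. In that case, by minimality, the two centres cannot both contain both points. Say $x_1\notin W_{x_2}$. Add to $\Delta'$ a small positive multiple of a pluricanonical divisor that contains $W_{x_2}$ and misses $x_1$. The result is unchanged near $x_1$ and is not lc at $x_2$, so it is adapted. In either case, we have found an adapted divisor with a smaller centre, and $\lambda$ has increased by less than $2(\Lambda-1)$.

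After at most $n$ steps the centre is a point. Relabelling if necessary, we have a divisor that is lc at $x_1$ with minimal centre $\{x_1\}$, and is not lc at $x_2$. By Lemma \ref{lem tie}, there is then a divisor $\Delta\in|\lambda K|_\Q$, with
$$\lambda<2n(\Lambda-1)<m-1,$$
that has $x_1$ as an isolated non-klt point and is not lc at $x_2$.

Let $\pi\colon X'\to X$ be a resolution that is an isomorphism over $X_\sm$. Write $K_{X'}=\pi^*K+R$, where $R$ is effective and $\pi$-exceptional, and let $\mathcal J$ be the multiplier ideal of $\pi^*\Delta+(m-1)R$. The divisor
$$(m-1)K_{X'}-\pi^*\Delta-(m-1)R\sim_\Q(m-1-\lambda)\pi^*K$$
is nef and big, so $H^1(X',\cO_{X'}(mK_{X'})\otimes\mathcal J)=0$ by Nadel vanishing. The subscheme defined by $\mathcal J$ contains $x_2$ and has $x_1$ as an isolated point. Hence some section of $mK_{X'}$ vanishes at $x_2$ but not at $x_1$.

In particular, $|mK_{X'}|$ is non-empty. As $x_1$ and $x_2$ were arbitrary, the $m$-canonical map is injective on the complement of the union of $\Sigma$ and the base locus. It is therefore birational.
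\end{proof}

\subsection{Small dimensions}
\label{subsec small}
The same arguments give a bound that is better than Theorem \ref{thm main} when $n$ is small. Carry out only the first step in the proof of Proposition \ref{prop halving}, in which $W=X$, $\mu=1$ and $b=n$. By Lemma \ref{lem degree} we may take $p>n/2e$, so that $c<2e$. This gives a divisor that is exceptional at $x$ with a proper centre, and with $1+\lambda<1+2e<13/2$.

Now use this divisor in place of $\Delta_0$ in the proof of Proposition \ref{prop isolated}. For curves one can take $\lambda\leq\frac12$, so the induction shows that $\Lambda=3\cdot(13/2)^{n-1}$ is allowed. Together with Theorem \ref{thm main}, this yields
$$m_n\leq\min\Big\{(2n)^{35},\ \big\lceil6n\,(13/2)^{n-1}\big\rceil\Big\},$$
which is less than $10^n$ for every $n\geq1$.

\end{document}
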